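\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\MCP}{\mathrm{MCP}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}

\title[Measure contraction in arbitrary step]{Measure contraction property for Carnot groups of arbitrary step}
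\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C17, 53C22, 53C23, 22E25, 49K15}
\keywords{sub-Riemannian geometry, Carnot groups, measure contraction property, abnormal minimizers, optimal transport}

\begin{document}

\begin{abstract}
We prove that a Carnot group of any step satisfies the $\MCP(0,N)$ for some finite $N$ as soon as its Lie algebra verifies a family of identities of Yang--Mills type. This applies to every complex Carnot group, with any left-invariant metric, although the distance need not be locally Lipschitz away from the diagonal. For metabelian groups, and so for all groups of step three, a single identity in the third layer is enough. It holds if and only if the group and all its step-two extensions have the measure contraction property.

In the groups covered by our theorem all length minimizers are normal and obey uniform derivative bounds, the squared distance is horizontally semiconcave, and Wasserstein geodesics issued from an absolutely continuous measure stay absolutely continuous before the final time.
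\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The measure contraction property of Ohta \cite{Ohta} and Sturm \cite{Sturm} is a synthetic lower Ricci bound that, unlike the curvature-dimension condition, can hold in sub-Riemannian geometry. The condition $\MCP(0,N)$ asks that a set, contracted with ratio $t$ along geodesics towards a point, keep at least the fraction $t^N$ of its measure (see Section~\ref{s:mcp}). On a Carnot group, with its Carnot--Carath\'eodory distance $d$ and Haar measure $\mu$, dilations reduce every $\MCP(K,N)$ to this case. We say that the group \emph{has the MCP} if it satisfies the $\MCP(0,N)$ for some finite $N$.

Juillet \cite{Juillet} discovered that the Heisenberg groups have the MCP, and Rifford \cite{Rifford} extended this to ideal Carnot groups. The best exponent was found by Rizzi \cite{Rizzi} in corank one, and by Barilari and Rizzi \cite{BR} for generalized H-type groups. There it equals the geodesic dimension, which is not so in general \cite{NZ}. The widest positive result is due to Badreddine and Rifford \cite{BadR}: a Carnot group has the MCP if $d$ is locally Lipschitz in charts away from the diagonal. This covers step two and the medium-fat groups of step three. Analyticity matters here, since a smooth compact structure of step two can fail the MCP \cite{RZ}.

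Beyond step two the picture changed with the work of Borza and Rizzi \cite{BoR}. They proved that the Engel group does not have the MCP and that, subject to the minimizing Sard property, neither does any group with an Engel quotient. The problem is thus to decide which Carnot groups of higher step have the MCP. We give algebraic answers, which do not involve the metric or the Lipschitz regularity of $d$.

\subsection{Carnot groups of arbitrary step}
Let $\g=\g_1\oplus\dots\oplus\g_s$ be the Lie algebra of a Carnot group $G$, and let $Y_1,\dots,Y_k$ be a basis of $V=\g_1$. For $X\in V$ consider the equation
\begin{equation}\label{eq:YM}
\sum_{i,j=1}^k S^{ij}[Y_i,[Y_j,X]]+[W,X]=0,
\end{equation}
whose unknowns are a symmetric positive definite matrix $S$ and a vector $W\in\g_2$. We call $G$ \emph{Yang--Mills} if there is a compact set of such pairs $(S,W)$ that contains a solution for each $X\in V$. For $S=\mathrm{Id}$ and $W=0$ one finds the relations of the Yang--Mills algebra of \cite{CD}. Equation \eqref{eq:YM} is the first of a sequence of similar identities, and $G$ is \emph{completely Yang--Mills} if it verifies them all (Definition~\ref{d:CYM}). Our main result is the following.

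\begin{theorem}\label{t:main}
Let $G$ be a completely Yang--Mills Carnot group, with any scalar product on $V$, and let $f=\frac12d(e,\cdot)^2$.
\begin{itemize}
\item[(a)] Every length minimizer is normal, hence analytic. For each $m$, the controls of minimizers of unit length and speed are bounded in $C^m([0,1],V)$.
\item[(b)] There is $C$ such that, for all $p\in G$ and $X\in V$,
\begin{equation}\label{eq:semiconcave}
f(p\exp X)+f(p\exp(-X))-2f(p)\le C|X|^2.
\end{equation}
\item[(c)] $G$ has negligible cut loci and satisfies the $\MCP(0,N)$ for some finite $N$.
\end{itemize}
\end{theorem}

All groups of step two are completely Yang--Mills. For them (b) is due to Dragoni, Liu and Zhang \cite{DLZ}, and (c) to \cite{Rifford,BadR}. In general Carnot groups (a) is false, as minimizers can be strictly abnormal \cite{GK} and even non-smooth \cite{CLN}.

A Carnot group is \emph{complex} if $\g$ is a complex Lie algebra and the layers are complex subspaces. These groups are always completely Yang--Mills.

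\begin{cor}\label{c:complex}
Every complex Carnot group, with any real scalar product on its first layer, satisfies the conclusions of Theorem~\ref{t:main}. In particular, every Carnot group is a Carnot subgroup of one that has the MCP, the same step and twice the dimension.
\end{cor}

Thus the complex Engel group and all free complex Carnot groups have the MCP. We know of no earlier examples of arbitrarily large step. These groups are in general beyond the reach of \cite{BadR}, see Example~\ref{ex:nonlip}.

\subsection{Necessity, and metabelian groups}
Call $G$ \emph{weakly Yang--Mills} if \eqref{eq:YM} can be solved for each $X$ with $S$ in a fixed compact set of positive definite matrices, and with no bound on $W$. The next result needs no Sard property.

\begin{theorem}\label{t:necessary}
A Carnot group that has the MCP is weakly Yang--Mills.
\end{theorem}

The weak condition passes to quotients and fails for the Engel group. Hence no Carnot group with an Engel quotient has the MCP, unconditionally.

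Recall that $G$ is \emph{metabelian} if $[\g,\g]$ is abelian, as is always the case in step at most three. A \emph{step-two extension} of $G$ is a Carnot subgroup of a product $G\times H$ that projects onto $G$, where $H$ is a Carnot group of step at most two. One such extension is $G$ itself. Another, denoted by $G^+$, is obtained by adding three generators and making the second layer free (Section~\ref{s:ext}).

\begin{theorem}\label{t:metabelian}
For a metabelian Carnot group $G$ the following are equivalent:
\begin{itemize}
\item[(i)] $G$ is Yang--Mills;
\item[(ii)] every step-two extension of $G$ has the MCP, for every scalar product;
\item[(iii)] $G^+$ has the MCP for some scalar product.
\end{itemize}
If $\dim\g_3=1$, or if $\dim[\g_2,X]$ is the same for all $X\in V\setminus\{0\}$, they are also equivalent to
\begin{itemize}
\item[(iv)] $G$ has the MCP for some scalar product.
\end{itemize}
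\end{theorem}

Three limits of these results should be noted. For a single metabelian group, the MCP is left undecided when the group is weakly Yang--Mills but not Yang--Mills. Outside the metabelian class \eqref{eq:YM} is not sufficient (Example~\ref{ex:eight}), and we do not claim that the complete condition is necessary. Finally, our proof gives no value for $N$.

\subsection{Consequences for optimal transport}
By Theorem~\ref{t:main}(a), geodesics do not branch. As in \cite{BR}, we can then apply the theorem of Cavalletti and Mondino \cite[Theorem 1.1]{CM} on non-branching MCP spaces, which gives the following.

\begin{cor}
Let $G$ and $N$ be as in Theorem~\ref{t:main}. Let $\mu_0=\rho_0\mu$ and $\mu_1$ be probability measures with finite second moment. The optimal plan for the cost $d^2$ is unique and induced by a map, and the Wasserstein geodesic has the form $\mu_t=\rho_t\mu$ for $t\in[0,1)$. If the supports are bounded, then $\|\rho_t\|_{L^\infty}\le(1-t)^{-N}\|\rho_0\|_{L^\infty}$.
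\end{cor}

\subsection{On the proof}
In \cite{BadR} the Lipschitz assumption bounds the covectors of minimizers. Minimizers then form a compact analytic family, and analytic geometry yields uniform estimates. In our setting the covectors may be unbounded, and minimizers are not known beforehand to be normal. We prove that every sequence of unit minimizers nevertheless has a subsequence lying in a compact analytic family (Proposition~\ref{p:tame}).

To do so we take an analytic approximation of the sequence and blow up the error. The limit solves a time-dependent nilpotent problem, which inherits the Yang--Mills identities. These force the limit to be normal, and its covector gives a better approximation. A lemma of linear algebra shows that the approximation is exact after finitely many rounds.

\section{Preliminaries}\label{s:prel}

We refer to \cite{ABB,AS} for the standard facts in this section.

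\subsection{Basic definitions}
A Carnot group $G$ is a simply connected Lie group whose Lie algebra has a grading $\g=\g_1\oplus\dots\oplus\g_s$ and is generated by $V=\g_1$. We fix a scalar product on $V$ and write $\delta_r$ for the dilations. Let $\HH=L^2([0,1],V)$, with norm $\|\cdot\|$. A control $u\in\HH$ defines a curve $\gamma_u$ by $\dot\gamma_u=\gamma_u\cdot u$ and $\gamma_u(0)=e$. The end-point map is $E(u)=\gamma_u(1)$, and
\[
f(p)=\tfrac12d(e,p)^2=\min\{\tfrac12\|u\|^2\mid E(u)=p\}.
\]
The sub-Laplacian is $\Delta=\sum_iY_i^2$, for an orthonormal basis of $V$ seen as left-invariant fields, and $\nabla$ is the horizontal gradient. ``Analytic'' means real-analytic, and on a compact interval it means analytic in a neighborhood. All intervals have non-empty interior.

\subsection{End-point maps of nilpotent systems}
Let $\mm$ be a nilpotent Lie algebra and $\exp\mm$ its simply connected group. A \emph{system} on a compact interval $J$ is a continuous curve $b:J\to\Hom(V,\mm)$. For $w\in L^2(J,V)$, let $g_w$ solve $\dot g=g\cdot b(t)w(t)$ starting from the identity, and let $E_b(w)$ be its final value. For $\nu\in\mm^*$ set
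\[
b^w(t)=\Ad_{g_w(t)}\circ\, b(t),\qquad \Phi^b_\nu(w)(t)=b^w(t)^*\nu\in V^*\simeq V.
\]
Differentiating $g_{w+v}g_w^{-1}$ gives
\begin{equation}\label{eq:variation}
E_b(w+v)=E_{b^w}(v)\,E_b(w).
\end{equation}
In particular, the right-trivialized differential of $E_b$ at $w$ is $v\mapsto\int b^wv\,dt$. A point is \emph{regular} if the differential is onto.

The maps $\log E_b$ and $\Phi^b_\nu$ are continuous polynomials in $w$, given by iterated integrals. If $b_n\to b$ uniformly and $\nu_n\to\nu$, they converge in $C^1$ on bounded sets. Moreover $E_{b_n}(w_n)\to E_b(w)$ whenever $w_n\rightharpoonup w$ weakly.

A \emph{minimizer} is a control of least norm in its fiber of $E_b$. Every non-empty fiber contains one. A control is \emph{normal} with covector $\nu$ if $w=\Phi^b_\nu(w)$. This is an ordinary differential equation for $g_w$, so $\nu$ determines $w$, and $w$ is analytic if $b$ is.

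The group $G$ corresponds to the constant system $V\hookrightarrow\g$ on $[0,1]$. In this case we write $c^u(t)=\Ad_{\gamma_u(t)}|_V$ and $\Phi_\lambda(u)=(c^u)^*\lambda$.

We will pass to the limit in quotients by varying ideals. Subspaces converge in the sense of the Grassmannian, and a limit of ideals is an ideal.

\begin{lemma}\label{l:perturb}
Let $\kk_n\to\kk$ be ideals of a nilpotent Lie algebra $\ff$, and let $g_n\to g$ in $\exp\ff$. Let $\Theta_n\to\Theta$ be maps from a Hilbert space to $\exp\ff$, converging in $C^1$ on bounded sets. Suppose that $\Theta(x)\equiv g$ modulo $\exp\kk$, and that $x$ is regular for the induced map into $\exp(\ff/\kk)$. Then there are $x_n\to x$ with $\Theta_n(x_n)\equiv g_n$ modulo $\exp\kk_n$ for large $n$.
\end{lemma}
\begin{proof}
Choose linear maps $\iota_n:\kk\to\kk_n$ converging to the inclusion of $\kk$. The maps $(x',\kappa)\mapsto\Theta_n(x')\exp(\iota_n\kappa)$ converge in $C^1$ on bounded sets. Their limit is a submersion at a point $(x,\kappa_0)$ where it takes the value $g$. Apply the implicit function theorem.
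\end{proof}

\section{Yang--Mills Carnot groups}\label{s:YM}

\subsection{Balanced systems}
A tensor $M=\sum M^{ij}Y_i\otimes Y_j\in V\otimes V$ is \emph{positive} if its symmetric part is positive definite. For $b_1,b_2\in\Hom(V,\mm)$ set
\[
[b_1,b_2]_M=\sum_{i,j}M^{ij}[b_1Y_i,b_2Y_j].
\]

\begin{definition}\label{d:CYM}
A smooth system $c$ is \emph{balanced} if for every $a\ge0$ and every $t$ there is a positive tensor $M$ such that
\begin{equation}\label{eq:balanced}
[c^{(a)}(t),c^{(a+1)}(t)]_M=0,
\end{equation}
where $c^{(a)}$ is the $a$-th derivative. Let $\MM=(\MM_a)_{a\ge0}$ be a sequence of compact sets of positive tensors. Then $c$ is \emph{$\MM$-balanced} if one can always take $M\in\MM_a$.

The group $G$ is \emph{completely Yang--Mills} if there is $\MM$ such that $t\mapsto\Ad_{\gamma(t)}|_V$ is $\MM$-balanced for every smooth horizontal curve $\gamma$.
\end{definition}

This is a property of the graded Lie algebra. Indeed, if $\gamma$ has control $u$, then up to the automorphism $\Ad_{\gamma(t)}$ the derivatives of $\Ad_{\gamma(t)}Y$ are $Y$, $[u,Y]$, $[\dot u,Y]+[u,[u,Y]]$, and so on. For $a=0$ and $u(t)=X$, condition \eqref{eq:balanced} reads
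\begin{equation}\label{eq:YM2}
\sum_{i,j}M^{ij}[Y_i,[Y_j,X]]=0.
\end{equation}
By the Jacobi identity this is \eqref{eq:YM}, with $S$ the symmetric part of $M$ and $W=\frac12\sum M^{ij}[Y_i,Y_j]$. So the case $a=0$ is exactly the Yang--Mills condition.

\begin{rmk}\label{r:closed}
Equation \eqref{eq:balanced} survives if $c$ is multiplied by a constant, or by an indeterminate $\zeta$ (so that it takes values in $\mm[\zeta]$), or if a component in an abelian factor is added. It also survives in the limit. Let $c_n\to c$ in $C^\infty(J,\Hom(V,\ff))$, and let $\kk_n\to\kk$ be ideals. If every $c_n$ is $\MM$-balanced modulo $\kk_n$, then $c$ is $\MM$-balanced modulo $\kk$, because each $\MM_a$ is compact.
\end{rmk}

\subsection{Examples}
\begin{lemma}\label{l:examples}
Complex Carnot groups and metabelian Yang--Mills groups are completely Yang--Mills.
\end{lemma}
\begin{proof}
In the complex case take a complex basis $Z_j$ of $V$ and $M=\sum_j(Z_j\otimes Z_j+iZ_j\otimes iZ_j)$, in the real tensor product. Then $[b_1,b_2]_M=0$ for all complex-linear $b_1,b_2$, and the derivatives of $\Ad_{\gamma(t)}|_V$ are complex-linear.

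In the metabelian case $c^{(a)}$ has values in $[\g,\g]$ for $a\ge1$, so \eqref{eq:balanced} holds for every $M$.
\end{proof}

\begin{example}
Let $\R^p$, with $p\ge2$, act by partial derivatives on the space $\mathcal P$ of harmonic polynomials of degree less than $s$. The algebra $\R^p\ltimes\mathcal P$ is metabelian and stratified of step $s$. Its first layer is the sum of $\R^p$ and of the homogeneous polynomials of degree $s-1$ in $\mathcal P$. It satisfies \eqref{eq:YM} with $S=\mathrm{Id}$ and $W=0$.
\end{example}

\begin{example}[A non-Lipschitz distance]\label{ex:nonlip}
Consider the complex algebra with basis $X,Y_1,\dots,Y_4$ and brackets $[X,Y_j]=Y_{j+1}$ for $j\le3$, with $|Y_1|=1$. If a control $Y_1+v$ reaches $p_\eta=\exp(Y_1+\eta Y_4)$, then $\int v=0$, so $\|Y_1+v\|^2=1+\|v\|^2$. The $Y_4$ coordinate of the end-point is cubic in the $X$ component of $v$, so $|\eta|\le C\|v\|^3$ when $\|v\|\le1$. Hence $d(e,p_\eta)^2\ge d(e,p_0)^2+c|\eta|^{2/3}$ for small $\eta$, with $c>0$.
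\end{example}

\subsection{Step-two extensions}\label{s:ext}
If $G'$ is a step-two extension of $G$, the projection $\g'\to\g$ is onto, and it is bijective on the layers of degree at least three. Positive tensors can be pushed forward along $V'\to V$. They can also be lifted, by adding a fixed positive tensor on the kernel. By \eqref{eq:YM2}, $G'$ is Yang--Mills if and only if $G$ is. Likewise $G'$ is metabelian if and only if $G$ is.

Let $\mathfrak h$ be the free nilpotent algebra of step two on $V\oplus\R^3$. The Lie algebra of $G^+$ is the subalgebra of $\g\oplus\mathfrak h$ generated by the elements $(X,X+\kappa)$, with $X\in V$ and $\kappa\in\R^3$.

\section{Measure contraction property and sub-Laplacian}\label{s:mcp}

\begin{definition}[Ohta \cite{Ohta}]
The group $G$ satisfies the $\MCP(0,N)$ if for every Borel set $A$ with $0<\mu(A)<\infty$ there is a measure $\Pi$ on the constant-speed minimizing geodesics $\gamma:[0,1]\to G$ issued from $e$ such that
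\[
(\mathrm{ev}_1)_\sharp\Pi=\mu|_A,\qquad(\mathrm{ev}_t)_\sharp\Pi\le t^{-N}\mu\quad\text{for }t\in(0,1],
\]
where $\mathrm{ev}_t(\gamma)=\gamma(t)$.
\end{definition}

We will verify it through the following criterion.

\begin{prop}[{\cite[Propositions 2.2 and 2.5]{BadR}}]\label{p:criterion}
Suppose that the end-points of non-regular minimizers form a null set. Then $f$ is smooth on an open set $\mathcal O$ of full measure, whose points are reached by a unique minimizer. The $\MCP(0,N)$ holds if and only if $\Delta f\le N$ on $\mathcal O$.
\end{prop}

In the opposite direction we use the next lemma, which assumes nothing on the cut locus. The idea of averaging the excess function against the heat kernel comes from Colding and Naber \cite{CN}.

\begin{lemma}[Cheap detours]\label{l:detour}
Let $G$ satisfy the $\MCP(0,N)$. There are $\eps_0>0$ and, for each non-empty open set $O\subset G$, a constant $C_O$ with the following property. For every normal control $u$ with covector $|\lambda|\le\eps_0$ and every $r>0$, there are $q\in O$ and $v\in\HH$ such that
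\[
E(u+v)=E(u)\,\delta_r(q),\qquad\|v\|\le C_O\,r.
\]
\end{lemma}
\begin{proof}
\textbf{Step 1.} We show that $\Delta f\le N$ in the sense of distributions. Let $x:G\to V$ be the first-layer coordinate. By Pansu's theorem \cite{Pansu}, $d_e=d(e,\cdot)$ is differentiable at almost every $p$, with $|\nabla d_e|\le1$. Let $\gamma$ be a minimizing geodesic from $e$ to such a point $p\ne e$, and set $\xi_t=(x(p)-x(\gamma(t)))/(1-t)$. Then $|\xi_t|\le d_e(p)$, and $\langle\nabla d_e(p),\xi_t\rangle\to d_e(p)$ as $t\to1$. Hence $\xi_t\to\nabla f(p)$.

Let $\varphi\ge0$ be a test function, and take for $A$ a ball containing its support. Then
\[
\int\frac{\varphi(\gamma(t))-\varphi(\gamma(1))}{1-t}\,d\Pi\le\frac{t^{-N}-1}{1-t}\int\varphi\,d\mu.
\]
By dominated convergence, $-\int\langle\nabla\varphi,\nabla f\rangle\,d\mu\le N\int\varphi\,d\mu$.

\textbf{Step 2.} Extend $u$ to $[0,2]$ as a normal control. In this step norms are taken on $[0,2]$. If $\eps_0$ is small and $u+v$ has the same end-point as $u$ at time $2$, we claim that
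\begin{equation}\label{eq:stable}
\tfrac12\|u+v\|^2-\tfrac12\|u\|^2\ge\tfrac14\|v\|^2.
\end{equation}
For $\|v\|\ge1$ this holds because $\|u\|\le\frac14$. For $\|v\|\le1$, \eqref{eq:variation} gives $0=\log E_{c^u}(v)=\int c^uv+O(\|v\|^2)$. Hence $|\langle u,v\rangle|=|\lambda(\int c^uv)|\le C\eps_0\|v\|^2$, which proves the claim.

Put $p_i=\gamma_u(i)$ and
\[
\mathsf e(q)=f(p_1q)+f(p_2^{-1}p_1q)-\tfrac12\|u\|^2.
\]
Concatenate minimizers from $e$ to $p_1q$ and from $p_1q$ to $p_2$, and call the result $u+v$. By \eqref{eq:stable}, $\|v\|^2\le4\mathsf e(q)$. In particular $\mathsf e\ge0$. Also $\mathsf e(e)=0$, since $u$ is itself a competitor.

\textbf{Step 3.} The heat kernel $h_t$ of $\Delta$ is a positive Schwartz function, and $\delta_r$ pushes $h_1\mu$ to $h_{r^2}\mu$, see \cite{VSC}. The function $\mathsf e$ is continuous, has polynomial growth and satisfies $\Delta\mathsf e\le2N$. Thus $\frac{d}{dt}\int\mathsf e\,h_t\,d\mu\le2N$, and
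\[
\int\mathsf e(\delta_rq)\,h_1(q)\,d\mu(q)\le2Nr^2.
\]
Some $q\in O$ therefore has $\mathsf e(\delta_rq)\le2Nr^2/\int_Oh_1\,d\mu$. Restrict the corresponding $v$ to $[0,1]$.
\end{proof}

\section{Geodesics of balanced systems}\label{s:geod}

\subsection{Controllability}
The \emph{span} of a system $c$ is the linear span of the vectors $c(t)Y$. If $c$ is analytic, its span is the same on all subintervals. The next proof is a saturation argument in the style of Jurdjevic and Kupka \cite{JK}. A related argument, under the stronger assumption that individual brackets $[Y,[Y,X]]$ can be cancelled, appears in \cite{LM}.

\begin{lemma}\label{l:control}
Let $c$ be an analytic balanced system on $J$, and let $\nn$ be the Lie algebra generated by its span. Every point of $\exp\nn$ is the image of a regular point of $E_c:L^2(J,V)\to\exp\nn$.
\end{lemma}
\begin{proof}
For a system $b$ and a subinterval $I$, let $R_b(I)$ be the closure of $E_b(L^2(I,V))$. Let $F$ be the free nilpotent group on $V$ with the same step as $\nn$, and let $b_t:F\to\exp\nn$ be the homomorphism extending $b(t)$. Running quickly along a horizontal path from $e$ to $x$ in $F$, at times close to $t$, we find
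\begin{equation}\label{eq:impulse}
b_t(x)\in R_b(I)\qquad\text{for all }x\in F,\ t\in I.
\end{equation}
In the first two steps, $b=c^{(a)}$ for some $a\ge0$.

\textbf{Step 1.} Fix $t$ and define a polynomial map $\xi:F\to\nn$ by $\xi(x)=(\partial_tb_t(x))\,b_t(x)^{-1}$. We claim that the convex hull of $\xi(F)$ contains $b'(t)V$.

We have $\xi(xy)=\xi(x)+\Ad_{b_t(x)}\xi(y)$. The left-invariant derivatives of $\xi$ are therefore
\[
Y_j\xi(x)=\Ad_{b_t(x)}b'(t)Y_j,\qquad Y_iY_j\xi(x)=\Ad_{b_t(x)}[b(t)Y_i,b'(t)Y_j].
\]
By \eqref{eq:balanced}, $\mathcal L\xi=0$ for some $\mathcal L=\sum M^{ij}Y_iY_j$ with $M$ positive. This operator is homogeneous of degree two. It is the sum of the squares of a basis of $V$, plus a vector field.

Let $\ell\in\nn^*$ be bounded above on $\xi(F)$. If $\ell\circ\xi$ were not constant, its homogeneous component $P\ne0$ of top degree would satisfy $\mathcal LP=0$, $P\le0$ and $P(e)=0$. This contradicts Bony's strong maximum principle \cite{Bony}. So $\ell\circ\xi\equiv\ell(\xi(e))=0$. It follows that the convex hull of $\xi(F)$ equals its linear span, which contains the vectors $Y\xi(e)=b'(t)Y$.

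\textbf{Step 2.} We prove that $R_{b'}(I)\subset R_b(I)$. Piecewise constant controls are dense, so it suffices to treat a constant control $Y$ on $I=[t_0,t_1]$. Let $g$ be its trajectory for $b'$. Given $t\in[t_0,t_1)$, write $-b'(t)Y=\sum_i\theta_i\xi(x_i)$ as a convex combination. Divide $[t,t+\tau]$ into consecutive intervals $[s_{i-1},s_i]$ of length $\theta_i\tau>0$. By \eqref{eq:impulse}, $R_b([t,t+\tau])$ contains
\[
\prod_ib_{s_{i-1}}(x_i)\,b_{s_i}(x_i)^{-1}=\exp\big(\tau b'(t)Y+O(\tau^2)\big).
\]
Let $D(t)$ be the distance from $g(t)$ to $R_b([t_0,t])$ in a right-invariant Riemannian metric, with $D(t_0)=0$. The last formula gives $D(t+\tau)\le D(t)+o(\tau)$ as $\tau\downarrow0$. The sets $R_b([t_0,t])$ increase with $t$, so also $D(t)\le D(t')+C(t-t')$ for $t'<t$. Fix $\eta>0$. By the second inequality, the set where $D(t)\le\eta(t-t_0)$ has a largest element. By the first, that element is $t_1$. Hence $D(t_1)=0$.

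\textbf{Step 3.} By Step 2 and \eqref{eq:impulse}, $\exp(c^{(a)}(t)Y)\in R_c(I)$ for all $a$, $Y$ and $t\in I$. Fix $t$ in the interior of $I$. Using consecutive short intervals tending to $t$, we see that $R_c(I)$ contains all finite products of these elements. By analyticity the vectors $c^{(a)}(t)Y$ generate $\nn$. So $R_c(I)=\exp\nn$ for every $I$.

Split $J$ into halves $J_1$ and $J_2$. The Zariski closures of the images under $E_c$ of the finite-dimensional subspaces of $L^2(J_1,V)$ form a directed family of irreducible varieties. One of maximal dimension contains all the others, so it is $\exp\nn$. A dominant polynomial map has regular points. Thus the images of regular points in $L^2(J_1,V)$ form a non-empty open set. Its product with the dense set $E_c(L^2(J_2,V))$ is the whole group.
\end{proof}

We often apply the lemma to the balanced system $\zeta c$. Let $U$ be the span of $c$. The subalgebra $\hat\nn\subset\nn[\zeta]$ generated by $\zeta U$ is finite-dimensional and stratified, with first layer $\zeta U$. Evaluation at $\zeta=h$ is a homomorphism $\hat\nn\to\nn$, onto for $h\ne0$, and it sends $E_{\zeta c}(v)$ to $E_c(hv)$. Let $\varrho$ be a homogeneous norm on $\exp\hat\nn$.

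\begin{cor}\label{c:flex}
In the setting of Lemma~\ref{l:control}:
\begin{itemize}
\item[(i)] for each $A\in U$ there is $v$ such that $E_c(hv)=\exp(hA)$ for all $h\in\R$;
\item[(ii)] $E_c$ has arbitrarily small regular points with image $e$;
\item[(iii)] there is $C$ such that each $g\in\exp\hat\nn$ equals $E_{\zeta c}(v)$ for some $v$ with $\|v\|\le C\varrho(g)$.
\end{itemize}
\end{cor}
\begin{proof}
For (i), solve $E_{\zeta c}(v)=\exp(\zeta A)$. Next let $v_0$ be a regular point of $E_{\zeta c}$ with image $e$. The controls $hv_0$ with $h\ne0$ give (ii). The image of the unit ball around $v_0$ is a neighborhood of $e$, and $E_{\zeta c}(hv)=\delta_hE_{\zeta c}(v)$. This gives (iii).
\end{proof}

\subsection{Normality of minimizers}
We need a version with drift of a theorem of Sussmann \cite{Sussmann}. We prove it by his induction on the number of controls.

\begin{lemma}\label{l:sussmann}
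A minimizer of an analytic system is analytic on some subinterval.
\end{lemma}
\begin{proof}
Consider more generally $\dot x=f_0(x)+\sum_{i=1}^rw_if_i(x)$ on an analytic manifold, with analytic fields. Assume that time is part of the state, that is, some analytic function $t$ has $f_0t=1$ and $f_it=0$ for $i\ge1$. The cost is $\int L(x,w)$, where $L$ is analytic, and is a polynomial of degree two in $w$ with positive definite quadratic part. We prove by induction on $r$ that a minimizer with fixed end-points, and its control, are analytic on a subinterval. The case $r=0$ is clear.

Restrict to the orbit containing the trajectory. By the Hermann--Nagano theorem \cite{AS}, $\ker dt$ is then spanned by the brackets $[f_{i_1},[\dots,f_{i_m}]]$ with $i_m\ne0$. Apply the Lagrange multiplier rule to the end-point map, with values in a level set of $t$. We get $\nu\in\{0,1\}$ and a lift $(x,p)$ solving the Hamilton equations of $\langle p,f_0+\sum w_if_i\rangle-\nu L$, with $\langle p,f_i\rangle=\nu\,\partial_{w_i}L$. If $\nu=1$, then $w$ is an analytic function of $(x,p)$ and we are done.

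If $\nu=0$, then $p$ does not vanish on $\ker dt$ at the final time. Among the brackets above, take a shortest one whose pairing with $p$ is not identically zero. It has the form $[f_j,h]$, with $\langle p,h\rangle\equiv0$. Differentiating the last identity,
\[
\langle p,[f_0,h]\rangle+\sum_{i=1}^rw_i\langle p,[f_i,h]\rangle=0\qquad\text{a.e.}
\]
The pairings in this formula do not all vanish identically. So the coefficient of some $w_i$, say of $w_r$, is nowhere zero on a subinterval. There $w_r$ is an affine function of $w_1,\dots,w_{r-1}$, with coefficients analytic on an open subset of the cotangent bundle.

Substitute this expression in the Hamilton equations and in $L$. We obtain a problem of the same type, with $r-1$ controls. The lift is a minimizer for it, because competitors project to competitors with the same cost. The induction hypothesis applies.
\end{proof}

Call an analytic system $b$ on $[0,1]$ \emph{admissible} if, for every $w\in\HH$, the system $b^w$ is balanced on each compact interval where $w$ is analytic.

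\begin{prop}[Normality]\label{p:normal}
Every minimizer $w$ of an admissible system $b$ is normal. Suppose moreover that $z\in\mm$ is central and that, for all $w'\in\HH$ and $\tau\in\R$,
\begin{equation}\label{eq:zmin}
E_b(w')=E_b(w)\exp(\tau z)\quad\Longrightarrow\quad\tfrac12\|w'\|^2+\tau\ge\tfrac12\|w\|^2.
\end{equation}
Then $w$ has a covector $\nu$ with $\nu(z)=-1$.
\end{prop}
\begin{proof}
\textbf{Step 1.} By Lemma~\ref{l:sussmann}, $w$ is analytic on a compact interval $J$. The system
\[
Y\mapsto\big(b^w(t)Y,\langle w(t),Y\rangle\big)\in\mm\oplus\R
\]
is analytic and balanced on $J$. Let $\tilde U$ be its span. By Corollary~\ref{c:flex}(i) and \eqref{eq:variation}, for each $(A,\sigma)\in\tilde U$ there is $v$ supported in $J$ with
\begin{equation}\label{eq:lines}
E_b(w+hv)=\exp(hA)E_b(w)\quad\text{for all }h,\qquad\langle w,v\rangle=\sigma.
\end{equation}
By minimality, $(0,1)\notin\tilde U$. So a functional of the form $(\nu,-1)$ vanishes on $\tilde U$. This says that $w=\Phi^b_\nu(w)$ on $J$.

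\textbf{Step 2.} Let $[t_0,t_1]\supset J$ be the largest interval on which $w=\Phi^b_\nu(w)$, and suppose that $t_1<1$. Let $\bar w$ equal $w$ on $[0,t_1]$, and continue it a little beyond $t_1$ by solving the normal equation with covector $\nu$. From time $t_0$ on, $c=b^{\bar w}$ is analytic and $\bar w=c^*\nu$. In particular $c$ has there the same span as on $J$.

Let $v$ equal $w-\bar w$ on $[t_1,t_1+\tau]$ and zero elsewhere, and let $g=E_{\zeta c}(v)$. Then $\varrho(g)\le C\|v\|_{L^1}\le C\sqrt\tau\,\|v\|$. By Corollary~\ref{c:flex}(iii) there is $\tilde v$ supported in $J$ with
\[
E_{\zeta c}(\tilde v)=g,\qquad\|\tilde v\|\le C'\sqrt\tau\,\|v\|,
\]
where $C'$ does not depend on $\tau$. Setting $\zeta=1$, we see that $\bar w+\tilde v$ and $w=\bar w+v$ reach the same point at time $t_1+\tau$. Comparing first layers, $\int c\tilde v=\int cv$, and so $\langle\bar w,\tilde v\rangle=\langle\bar w,v\rangle$.

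Minimality now gives $\|v\|\le\|\tilde v\|$. Hence $v=0$ for small $\tau$, against the choice of $t_1$. So $t_1=1$. The same argument backwards in time gives $t_0=0$.

\textbf{Step 3.} Now $w$ is analytic, and we can take $J=[0,1]$ in Step 1. If $(\tau z,\sigma)\in\tilde U$, then \eqref{eq:zmin} and \eqref{eq:lines} give $h(\sigma+\tau)+O(h^2)\ge0$, so $\sigma+\tau=0$. Therefore $(0,1)\notin\tilde U+\R(z,-1)$. Choose $(\nu,-1)$ vanishing on this space.
\end{proof}

\section{Compactness of minimizers}\label{s:compact}

\subsection{Tame sequences}
A sequence of vector-valued functions $a_n$ on $[0,1]$ is \emph{tame} if $a_n=A(\theta_n,\cdot)$ for large $n$, where $\theta_n\to0$ in some $\R^q$ and $A$ is analytic near $\{0\}\times[0,1]$. A tame sequence converges in $C^\infty$ to an analytic function. Finitely many tame sequences can be given a common parameter.

By analytic dependence on parameters, the solutions of a polynomial differential equation with tame coefficients and fixed initial value are tame, provided that the limit solution exists on $[0,1]$. In particular, if the controls $a_n$ are tame, so are the systems $c^{a_n}$.

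\begin{lemma}\label{l:basis}
Let $a_n$ be tame. Along a subsequence, the components of $a_n$ are linear combinations of the components of a tame sequence $\psi_n:[0,1]\to\R^m$ whose limit has linearly independent components.
\end{lemma}
\begin{proof}
Apply the Gram--Schmidt process in $L^2([0,1])$ to the components of $A(\theta,\cdot)$. Suppose that we have built analytic functions $\Psi^1,\dots,\Psi^i$, orthonormal for each $\theta$. Let $B(\theta,t)$ be the next component minus its projection on their span. If $B\equiv0$, skip it.

Otherwise apply resolution of singularities \cite[Corollary 4.9]{BM} to $\beta(\theta)=\int_0^1B^2dt$. It provides a proper surjective analytic map from a manifold onto a neighborhood of $0$, whose composition with $\beta$ is locally a monomial times a non-vanishing function. Lift the points $\theta_n$, pass to a convergent subsequence, and use coordinates centered at the limit as the new parameter.

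If $\theta^j$ divides $\beta$, then $B$ vanishes on $\{\theta^j=0\}$, so $\theta^j$ divides $B$. Repeating this, $B$ is a monomial in $\theta$ times an analytic function $\tilde B$ with $\tilde B(0,\cdot)\ne0$. By continuity $\tilde B$ is orthogonal to $\Psi^1,\dots,\Psi^i$. Set $\Psi^{i+1}=\tilde B/\|\tilde B\|$. At the end, take $\psi_n=\Psi(\theta_n,\cdot)$.
\end{proof}

Let $\ff$ be the free nilpotent Lie algebra of step $s$ on $\R^m\otimes V$. We regard $\psi:[0,1]\to\R^m$ as the system $Y\mapsto\psi(t)\otimes Y$ in $\ff$. If $\psi$ has independent components, its span generates $\ff$.

The next lemma is what makes our iteration stop. It is a variant of the known fact that weighted least-squares solutions are governed by finitely many basic solutions, see \cite{BT}.

\begin{lemma}[Finite list]\label{l:list}
Let $T_0,\dots,T_{s-1}$ be affine maps from $\R^D$ to normed spaces. There is a set $\Lambda\subset\R^D$ with at most $2^{s(D+1)}$ elements such that, for all weights $x_j>0$ and all $\lambda\in\R^D$,
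\[
\min_{\lambda'\in\Lambda}\,\max_j\,x_j\|T_j(\lambda')\|\le(D+1)^2\max_j\,x_j\|T_j(\lambda)\|.
\]
\end{lemma}
\begin{proof}
The image of $T_j$ spans a space of dimension at most $D+1$. The coordinates $\ell_\alpha$ of $T_j$ in an Auerbach basis of this space satisfy $\max|\ell_\alpha|\le\|T_j\|\le(D+1)\max|\ell_\alpha|$. Collect these affine functions for all $j$, and let $\bar\ell_\alpha$ be their linear parts. For each index set $B$ such that $(\bar\ell_\beta)_{\beta\in B}$ is a basis of the span of all the $\bar\ell_\alpha$, choose a common zero $\lambda_B$ of $(\ell_\beta)_{\beta\in B}$. Let $\Lambda$ be the set of these points.

Give each $\ell_\alpha$ the weight $x_\alpha$ of the map it comes from. Choose $B$ maximizing the volume spanned by $(x_\beta\bar\ell_\beta)_{\beta\in B}$. By Cramer's rule, $x_\alpha\bar\ell_\alpha=\sum_{\beta\in B}\kappa_{\alpha\beta}x_\beta\bar\ell_\beta$ with $|\kappa_{\alpha\beta}|\le1$. Evaluating at $\lambda-\lambda_B$ gives
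\[
x_\alpha\ell_\alpha(\lambda_B)=x_\alpha\ell_\alpha(\lambda)-\sum_{\beta\in B}\kappa_{\alpha\beta}\,x_\beta\ell_\beta(\lambda),
\]
and the estimate follows.
\end{proof}

\subsection{Minimizers are tame}
In the rest of this section $G$ is completely Yang--Mills.

\begin{prop}\label{p:tame}
Every sequence of minimizers $u_n$ of $G$ with $\|u_n\|=1$ has a tame subsequence.
\end{prop}
\begin{proof}
For $\lambda\in\g^*$, expand in homogeneous polynomials of $v\in\HH$:
\[
\Phi_\lambda(u_n+v)-u_n=\sum_{j=0}^{s-1}T_{n,j}(\lambda)(v).
\]
Each $T_{n,j}$ is affine in $\lambda$. We measure polynomials by their supremum on the unit ball of $\HH$. Lemma~\ref{l:list} gives covectors $\lambda_n^1,\dots,\lambda_n^R$, with $R$ independent of $n$. Let $a_n^r$ be the normal control with covector $\lambda_n^r$.

\smallskip
\noindent\emph{Claim. If $a_n$ is a tame sequence of controls and $\eps_n=\|u_n-a_n\|>0$, then there is $r$ such that, along a subsequence, $a_n^r$ is tame and $\|u_n-a_n^r\|=o(\eps_n)$.}
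\smallskip

The Claim implies the proposition. Start from $a_n=0$ and apply it repeatedly. Each error is of strictly smaller order than the previous ones, so no index $r$ occurs twice. After at most $R$ rounds the Claim can no longer be applied, which means that $u_n=a_n$ along a subsequence.

We now prove the Claim, passing to subsequences without further mention.

\textbf{Step 1: blow-up.} Write $u_n=a_n+\eps_nw_n$, so that $\|w_n\|=1$. We may assume that $\eps_n$ converges and that $w_n\rightharpoonup w$. Apply Lemma~\ref{l:basis} to the pair $(c^{a_n},a_n)$, obtaining $\psi_n\to\psi$. Let $\tilde\ff=\ff\oplus\R z$, with $z$ central. As $\ff$ is free, there are homomorphisms $\pi_n:\tilde\ff\to\g\oplus\R$ with
\[
\pi_n(\psi_n(t)\otimes Y)=\big(\eps_nc^{a_n}(t)Y,\ \eps_n^{-1}\langle a_n(t),Y\rangle\big),\qquad\pi_n(z)=(0,1).
\]
We use the same symbol for the group homomorphisms. By \eqref{eq:variation}, for all $v\in\HH$,
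\begin{align}
\pi_n(E_{\psi_n}(v))&=\big(E(a_n+\eps_nv)E(a_n)^{-1},\ \eps_n^{-1}\langle a_n,v\rangle\big),\label{eq:pi1}\\
\pi_n(\psi_n^v(t)Y)&=\big(\eps_nc^{a_n+\eps_nv}(t)Y,\ \eps_n^{-1}\langle a_n(t),Y\rangle\big).\label{eq:pi2}
\end{align}
The maps $\pi_n$ need not converge, but we may assume that their kernels $\kk_n$ converge to an ideal $\kk$. Let $\mm=\tilde\ff/\kk$, let $\mm'$ be the image of $\ff$ in $\mm$, and let $b$ be the image of the system $\psi$. Then $\mm=\mm'+\R z$, and the span of $b$ generates $\mm'$.

On a compact interval where $v$ is analytic, $\psi_n^v\to\psi^v$ in $C^\infty$. By \eqref{eq:pi2}, $\psi_n^v$ is there $\MM$-balanced modulo $\kk_n$. By Remark~\ref{r:closed}, $b$ is admissible.

\textbf{Step 2: the limit is a minimizer.} We show that
\begin{equation}\label{eq:limitmin}
E_b(w')=E_b(w)\exp(\tau z)\quad\Longrightarrow\quad\tfrac12\|w'\|^2+\tau\ge\tfrac12.
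\end{equation}
We may replace $w'$ by a minimizer in its fiber, which is analytic by Proposition~\ref{p:normal}. The balanced system $b^{w'}$ agrees with $b$ modulo $[\mm',\mm']$, so its span generates $\mm'$. By Corollary~\ref{c:flex}(ii) and \eqref{eq:variation}, $w'$ is a limit of regular points of $E_b:\HH\to\exp\mm'$ lying in the same fiber. So it is enough to prove \eqref{eq:limitmin} when $w'$ is regular.

Apply Lemma~\ref{l:perturb} at the point $(w',\tau)$, with $\Theta_n(v,\sigma)=E_{\psi_n}(v)\exp(-\sigma z)$ and $g_n=E_{\psi_n}(w_n)$. By \eqref{eq:pi1}, we get $(w_n',\tau_n)\to(w',\tau)$ with
\[
E(a_n+\eps_nw_n')=E(u_n),\qquad\eps_n^{-1}\langle a_n,w_n'-w_n\rangle=\tau_n.
\]
Since $u_n$ is a minimizer, $\|a_n+\eps_nw_n'\|^2\ge\|a_n+\eps_nw_n\|^2$. Expanding and dividing by $2\eps_n^2$ gives $\frac12\|w_n'\|^2+\tau_n\ge\frac12$. This proves \eqref{eq:limitmin}.

Taking $(w',\tau)=(w,0)$ we get $\|w\|=1$, so $w_n\to w$ strongly and \eqref{eq:zmin} holds. By Proposition~\ref{p:normal} there is $\nu\in\kk^\perp\subset\tilde\ff^*$ with
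\[
w=\Phi^\psi_\nu(w),\qquad\nu(z)=-1.
\]

\textbf{Step 3: choice of the covector.} For $\lambda\in\g^*$ let $\nu_n(\lambda)=\pi_n^*(\eps_n^{-2}\lambda,-1)$. These are exactly the elements of $\kk_n^\perp$ taking the value $-1$ at $z$. By \eqref{eq:pi2},
\begin{equation}\label{eq:conj}
\Phi^{\psi_n}_{\nu_n(\lambda)}(v)=\eps_n^{-1}\big(\Phi_\lambda(a_n+\eps_nv)-a_n\big),
\end{equation}
and consequently
\begin{equation}\label{eq:expand}
\Phi^{\psi_n}_{\nu_n(\lambda)}(w_n+v)-w_n=\sum_{j=0}^{s-1}\eps_n^{j-1}T_{n,j}(\lambda)(v).
\end{equation}
Since $\kk_n^\perp\to\kk^\perp$, there are $\lambda_n$ with $\nu_n(\lambda_n)\to\nu$. For $\lambda=\lambda_n$, the left side of \eqref{eq:expand} is bounded on the unit ball and tends to zero at $v=0$. So there are positive numbers $\eta_n\to0$ such that
\begin{equation}\label{eq:bounds}
\|T_{n,0}(\lambda_n)\|=O(\eta_n\eps_n),\qquad\eps_n^{j-1}\|T_{n,j}(\lambda_n)\|=O(1)\quad\text{for }j\ge1.
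\end{equation}
Use Lemma~\ref{l:list} with weights $x_0=(\eta_n\eps_n)^{-1}$ and $x_j=\eps_n^{j-1}$ for $j\ge1$. Along a subsequence, \eqref{eq:bounds} also holds for $\lambda_n^r$, with a fixed index $r$.

\textbf{Step 4: the new approximation.} Put $\nu_n'=\nu_n(\lambda_n^r)$. By \eqref{eq:expand} and \eqref{eq:bounds}, the maps $\Phi^{\psi_n}_{\nu_n'}$ are uniformly bounded on bounded sets, and $\Phi^{\psi_n}_{\nu_n'}(w_n)-w_n\to0$.

The sequence $\nu_n'$ is bounded. Otherwise $\nu_n'/|\nu_n'|$ has a limit point $\bar\nu\in\kk^\perp\setminus\{0\}$ with $\bar\nu(z)=0$ and $\Phi^\psi_{\bar\nu}\equiv0$. Evaluate the last identity at a regular point of $E_b:\HH\to\exp\mm'$, which exists by Lemma~\ref{l:control}. It shows that $\bar\nu$ vanishes on $\mm'$, hence on $\mm$, a contradiction.

So we may assume that $\nu_n'\to\nu'$, and then $w=\Phi^\psi_{\nu'}(w)$. The normal equation of $\psi_n$ with covector $\nu_n'$ has tame coefficients, and its limit has the solution $g_w$ on $[0,1]$. Hence its controls $\bar w_n=\Phi^{\psi_n}_{\nu_n'}(\bar w_n)$ are tame and converge to $w$. By \eqref{eq:conj}, $a_n+\eps_n\bar w_n$ is normal in $G$ with covector $\lambda_n^r$, so it equals $a_n^r$. This sequence is tame, and
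\[
\|u_n-a_n^r\|=\eps_n\|w_n-\bar w_n\|=o(\eps_n).\qedhere
\]
\end{proof}

We can now lift horizontal lines to straight lines in the space of controls, with a uniform bound.

\begin{prop}\label{p:lift}
There is $C$ such that, for every minimizer $u$ and every $X\in V$, there is $v\in\HH$ with $\|v\|\le C|X|$ and
\begin{equation}\label{eq:lift}
E(u+hv)=E(u)\exp(hX)\qquad\text{for all }h\in\R.
\end{equation}
\end{prop}
\begin{proof}
For $u=0$ take $v=X$. Since $E(ru)=\delta_rE(u)$, a control $v$ that works for $u$ also works for $ru$, for $r>0$. Arguing by contradiction, it is therefore enough to consider sequences $u_n$ and $X_n\to X$ of norm one, and to find bounded solutions $v_n$ along a subsequence.

By Proposition~\ref{p:tame} and Lemma~\ref{l:basis}, we may assume that there are a tame sequence $\psi_n\to\psi$, whose limit has independent components, and homomorphisms $\pi_n:\ff\to\g[\zeta]$ with
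\[
\pi_n(\psi_n(t)\otimes Y)=\zeta\,c^{u_n}(t)Y.
\]
We may also assume that $\ker\pi_n\to\kk$. By Remark~\ref{r:closed}, $\psi$ is balanced modulo $\kk$. By Lemma~\ref{l:control}, the class of $\exp(\psi(1)\otimes X)$ in $\exp(\ff/\kk)$ is the image of a regular point $v$. Lemma~\ref{l:perturb} gives $v_n\to v$ with
\[
\pi_n(E_{\psi_n}(v_n))=\pi_n\big(\exp(\psi_n(1)\otimes X_n)\big).
\]
Evaluating at $\zeta=h$, we get $E_{c^{u_n}}(hv_n)=\exp(h\Ad_{E(u_n)}X_n)$. By \eqref{eq:variation}, this is \eqref{eq:lift}.
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem~\ref{t:main} and Corollary~\ref{c:complex}}
The constant system $V\hookrightarrow\g$ is admissible, so all minimizers are normal by Proposition~\ref{p:normal}. A sequence of unit minimizers whose $C^m$ norms tend to infinity would have no tame subsequence, against Proposition~\ref{p:tame}. This proves (a).

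Let $u$ be a minimizer reaching $p$, and let $v$ be given by Proposition~\ref{p:lift}. Then
\[
f(p\exp X)+f(p\exp(-X))\le\tfrac12\|u+v\|^2+\tfrac12\|u-v\|^2\le2f(p)+C^2|X|^2,
\]
which is (b).

The sub-Riemannian exponential map sends $\lambda\in\g^*$ to the end-point of its normal control, so it factors through $E$. By (a), the end-point of a non-regular minimizer is a critical value of this smooth map. Such points form a null set by Sard's theorem. By (b), $\Delta f\le kC^2$ wherever $f$ is smooth. Proposition~\ref{p:criterion} gives (c), with $N=kC^2$.

Corollary~\ref{c:complex} follows from Lemma~\ref{l:examples} and the inclusion $\g\subset\g\otimes\mathbb C$. \qed

\subsection{Proof of Theorem~\ref{t:necessary}}\label{s:nec}
Let
\[
\mathcal K=\{\kappa\in V\mid[[\kappa,\g],\g]=0\}.
\]
By the Jacobi identity, every bracket of length three with an entry in $\mathcal K$ vanishes. So it is enough to solve \eqref{eq:YM} for unit vectors $X\perp\mathcal K$.

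Fix a small $\eps>0$. Consider a normal control, with covector of norm at most $\eps_0$, of the form
\begin{equation}\label{eq:u}
u(t)=\alpha(t)X+\kappa(t),\qquad\eps/2\le\alpha(t)\le\eps,\quad\kappa(t)\in\mathcal K.
\end{equation}
The choice $u=\eps X$ is enough for now, and another will be needed below. Constants may depend on $\eps$, but not on $X$ or on $r\in(0,1)$.

Let $O$ be bounded and open, and let $q$ and $v$ be given by Lemma~\ref{l:detour}. The curve $g=\gamma_u^{-1}\gamma_{u+v}$ solves $\dot g=g\cdot(u+v)-u\cdot g$ and ends at $\delta_rq$. The first three layers $y,z,\omega$ of $\log g$ satisfy
\[
\dot y=v,\qquad\dot z=[y,u]+\tfrac12[y,v],\qquad\dot\omega=[z,u]+\tfrac12[z,v]+\tfrac1{12}[y,[y,v]].
\]
We have $y=O(r)$ uniformly, $z(1)=O(r^2)$ and $\omega(1)=O(r^3)$. Integration by parts gives $\int[z,v]=\int[y,[y,u]]+O(r^3)$. Integrating the equation for $\omega$, we obtain
\begin{equation}\label{eq:third}
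\int_0^1\alpha\,[y,[y,X]]\,dt+2\Big[\int_0^1\alpha z\,dt,\,X\Big]=O(r^3).
\end{equation}

Let $Y_1,\dots,Y_k$ be orthonormal. Choose bounded open sets $O_l$ whose first-layer coordinates lie within $1/(2k)$ of $Y_l$. Let $y_l,z_l$ be the corresponding curves, and set
\[
S_r=\frac1{r^2}\sum_{l=1}^k\int_0^1\alpha\,y_l\otimes y_l\,dt,\qquad W_r=\frac2{r^2}\sum_{l=1}^k\int_0^1\alpha z_l\,dt.
\]
The curves $y_l/r$ are uniformly $\frac12$-H\"older. For each unit vector $\xi\in V$, one of them satisfies $|\langle\xi,y_l(1)/r\rangle|\ge1/(2\sqrt k)$. Hence $S_r$ stays in a compact set of positive definite tensors that does not depend on $X$. By \eqref{eq:third},
\begin{equation}\label{eq:approxYM}
\sum_{i,j}S_r^{ij}[Y_i,[Y_j,X]]+[W_r,X]=O(r).
\end{equation}
The subspace $[\g_2,X]$ is closed. So any limit point $S$ of $S_r$, as $r\to0$, solves \eqref{eq:YM} for some $W$. \qed

\subsection{Proof of Theorem~\ref{t:metabelian}}
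By Section~\ref{s:ext}, Lemma~\ref{l:examples} and Theorem~\ref{t:main}, (i) implies (ii). Clearly (ii) implies (iii) and (iv).

\textbf{Step 1.} Assume (iii). By Section~\ref{s:ext} it suffices to show that $G^+$ is Yang--Mills. We run the argument of Section~\ref{s:nec} in $G^+$, keeping the same notation. Now $\g_2\simeq\Lambda^2V$, and $\mathcal K$ contains orthonormal vectors $K_1,K_2,K_3$. For a unit vector $X\perp\mathcal K$ take
\[
u(t)=\eps\big(\cos(\eps t)X+\sin(\eps t)K_1+\cos(2\eps t)K_2+\sin(2\eps t)K_3\big).
\]
For $\lambda\in\g_1^*\oplus\g_2^*$ the normal equation reads $\langle u(0),Y\rangle=\lambda(Y)$ and $\langle\dot u,Y\rangle=\lambda([u,Y])$. Every skew-symmetric form on $V$ comes from $\g_2^*$. So $u$ is normal with a covector of size $O(\eps)$, and it has the form \eqref{eq:u} with $\alpha=\eps\cos(\eps t)$.

Let $y^\perp$ be the component of $y$ orthogonal to $X,K_1,K_2,K_3$. From $z(1)=O(r^2)$ we get $\int y\wedge u\,dt=O(r^2)$. Contracting with $K_3$ and projecting,
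\[
P:=\int_0^1\sin(2\eps t)\,y^\perp\,dt=O(r^2).
\]
Integration by parts gives $\int\alpha z\,dt=Q-\int\sin(\eps t)[y,u]\,dt$, with $Q\in\g_2$ of size $O(r^2)$. Since $[[y,u],X]=\alpha[[y^\perp,X],X]$, we conclude that
\[
\Big[\int_0^1\alpha z\,dt,\,X\Big]=\Big[Q-\frac\eps2[P,X],\,X\Big].
\]
Thus in \eqref{eq:approxYM} we can replace $W_r$ by a vector bounded independently of $r$ and $X$. Letting $r\to0$ proves (i).

\textbf{Step 2.} Assume (iv), so that $G$ is weakly Yang--Mills. If $W\mapsto[W,X]$ has constant rank on $\g_2$ for $|X|=1$, then it has a uniformly bounded right inverse on its image. So $W$ can be chosen bounded in \eqref{eq:YM}.

Suppose instead that $\dim\g_3=1$. The left side of \eqref{eq:YM2} is then a linear form $\ell_X(M)$, and the forms $\ell_X$ make up a vector space. Each non-zero $\ell_X$ vanishes somewhere on the open cone of positive tensors. So it takes opposite signs at the ends of some segment in this cone, and every nearby form has a zero on that segment. By compactness of the unit sphere in $\{\ell_X\mid X\in V\}$, finitely many segments suffice. This proves (i). \qed

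\medskip
We close by showing that the metabelian assumption cannot be dropped.

\begin{example}\label{ex:eight}
Let $\g$ have layers spanned by $\{X_1,X_2,Y\}$, $\{T,A_1,A_2\}$, $\{B\}$ and $\{Z\}$, with non-zero brackets
\begin{gather*}
[X_1,X_2]=T,\qquad[X_i,Y]=A_i,\qquad[X_1,A_2]=[A_1,X_2]=B,\\
[T,Y]=2B,\qquad[A_1,A_2]=[B,Y]=Z.
\end{gather*}
Declare $X_1,X_2,Y$ orthonormal. Equation \eqref{eq:YM} holds with $S=\mathrm{Id}$ and $W=0$. We show that $G$ does not have the MCP.

We have $G=R\rtimes H$, where $H$ is the Heisenberg group generated by $X_1,X_2$, and $R$ is the Heisenberg group with Lie algebra spanned by $Y,A_1,A_2,B,Z$. The control $u=\eps(\cos(\eps t)X_1+\sin(\eps t)X_2)$ is normal with covector $\eps(X_1^*+T^*)$. Put $c(t)=\Ad_{\gamma_u(t)}Y$.

Suppose that the MCP holds. Apply Lemma~\ref{l:detour}, for small $\eps$, to a bounded open set on which the $Y$ coordinate exceeds $1$. Write $\gamma_{u+v}=\rho h$ with $\rho\in R$ and $h\in H$, so that $\dot\rho=\rho\cdot\langle v,Y\rangle\Ad_hY$. Along a sequence $r\to0$, the curves $h$ tend uniformly to $\gamma_u$, and $\langle v,Y\rangle/r\rightharpoonup\dot y$ with $y(0)=0$ and $y(1)\ge1$.

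The end-point condition says that $\log\rho(1)$ is a multiple of $c(1)$ up to $O(r^2)$, and that its $Z$ coordinate is $O(r^4)$. Hence $\eta(t)=\int_0^tc\,\dot y$ satisfies
\[
\eta(1)=y(1)c(1),\qquad\int_0^1[\eta,\dot\eta]\,dt=0.
\]
Set $\xi=yc-\eta=\int_0^ty\,\dot c$, so that $\xi(1)=0$. Since $[c,\dot c]=0$, integration by parts gives $\int[\xi,\dot\xi]=\int[\eta,\dot\eta]=0$.

Now $\dot c\equiv\eps(\cos(\eps t)A_1+\sin(\eps t)A_2)$ modulo $B$, so $[\dot c(t'),\dot c(t)]=\eps^2\sin(\eps(t-t'))Z$. The function $\varphi(t)=\int_0^t\sin(\eps(t-t'))y(t')\,dt'$ therefore satisfies
\[
\varphi(0)=\varphi(1)=0,\qquad\ddot\varphi+\eps^2\varphi=\eps y,\qquad\int_0^1\varphi y\,dt=0.
\]
Thus $\int\dot\varphi^2=\eps^2\int\varphi^2$. For $\eps<\pi$ this forces $\varphi=0$ and then $y=0$, a contradiction.
\end{example}

\end{document}
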